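\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Beyond the Weil and Homma-Kim bounds]{Beyond the Weil and Homma-Kim bounds over fields of non-square order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X^n$ be an absolutely irreducible projective variety of dimension $n$ and degree $d$ over $\F_q$. We prove that, if $q$ is not a square, then $X^n$ has $O(q^n+d^{8/5}q^{n-2/5})$ rational points. The implied constant is absolute and the exponent $8/5$ cannot be lowered. The bound comes from a structure theorem valid over all finite fields: a plane curve with more points than this satisfies a Hermitian equation of small degree.
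\end{abstract}

\maketitle

\section{Introduction}

Homma and Kim \cite{HK1} proved that a hypersurface $X^n\subset\PP^{n+1}$ of degree $d$ and dimension $n\geq 2$ over $\F_q$, without $\F_q$-linear components, satisfies
$$N_q(X^n)\leq (d-1)q^n+dq^{n-1}+q^{n-2}+\dots+q+1,$$
where $N_q$ is the number of $\F_q$-points. The cases of equality were found in \cite{HK2} for surfaces and by Tironi \cite{T} in general. Apart from the extreme degrees $2$ and $q+1$, only the Hermitian surface and its cones occur, so that $q$ must be a square. Squares play a similar role for Weil's bound $N_q(X)\leq q+1+(d-1)(d-2)\sqrt q$ on absolutely irreducible plane curves, which is attained by the Fermat curves of degree dividing $\sqrt q+1$.

These facts leave open whether the two bounds have even the right order of magnitude when $q$ is not a square. Over a prime field they do not. There the method of St\"ohr and Voloch \cite{SV} gives $O(p+d^{4/3}p^{2/3})$ points for a plane curve \cite{GV, V}. This estimate needs the curve to be Frobenius classical for suitable linear series, which can fail as soon as the characteristic is small with respect to the degree (see \cite{HV, AB}). For Fermat curves over other fields, small power savings follow from sum-product estimates under conditions on subfields \cite{Z, M}. We know of no earlier power saving for arbitrary plane curves over, say, $\F_{2^s}$ with $s$ odd.

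Here we obtain one for all fields of non-square order, with no hypothesis on the characteristic, the singularities or the codimension.

\begin{thm}\label{main}
Suppose that $q$ is not a square. Let $X^n$ be an absolutely irreducible projective variety of dimension $n\geq 1$ and degree $d$ defined over $\F_q$. Then
$$N_q(X^n)\leq 3\cdot 10^4\,\max\{q^n,\ d^{8/5}q^{n-2/5}\}.$$
Moreover, for every $n$ there are nonsingular hypersurfaces over arbitrarily large fields of non-square order with $d\sim q^{2/3}$ and $N_q(X^n)\sim d^{8/5}q^{n-2/5}$.
\end{thm}

For $q^{1/4+\delta}\leq d\leq q^{2/3-\delta}$ this is smaller, by a power of $q$, than both the order $dq^n$ of the Homma-Kim bound and the order $d^2q^{n-1/2}$ of the Weil term. For instance, when $d$ is about $\sqrt q$ it replaces $q^{n+1/2}$ by $q^{n+2/5}$. Among the bounds of the form $O(q^n(1+d^4/q)^{\theta})$, the best exponent over fields of non-square order is therefore $\theta=2/5$, while square fields require $\theta\geq 1/2$.

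Theorem \ref{main} is deduced from a description of the plane curves which exceed this bound.

\begin{thm}\label{hermitian}
Let $q$ be any prime power and let $X\subset\PP^2$ be an absolutely irreducible curve of degree $d$ defined over $\F_q$ such that
$$N_q(X)\geq 10^3\max\{q,\ d^{8/5}q^{3/5}\}.$$
Then $q$ is a square and $X$ is a component of a curve
$$(M_1,\dots,M_l)\ A\ {}^t\!(M_1^{\sqrt q},\dots,M_l^{\sqrt q})=0,$$
where $A\neq 0$ is a matrix over $\F_q$ with ${}^t\!A=A^{(\sqrt q)}$, and $M_1,\dots,M_l$ are the monomials in $X_0,X_1,X_2$ of some degree $a<\sqrt q$ with
$$a\leq 10^8\,q^2d^5/N_q(X)^3.$$
\end{thm}

Thus the $a$-th Veronese map sends $X$ into a Hermitian variety. If $N_q(X)$ is within a constant factor of Weil's bound then $a=O(\sqrt q/d)$. This may be compared with the theorem of Korchm\'aros and Torres \cite{KT} that curves attaining Weil's bound exactly embed in Hermitian varieties.

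For hypersurfaces within a constant factor of the Homma-Kim bound we get the following consequence.

\begin{cor}\label{cor}
Suppose that $q$ is not a square and let $0<\delta\leq 1$. If a hypersurface $X^n\subset\PP^{n+1}$ of degree $d$ over $\F_q$ has at least $\delta dq^n$ rational points, then one of the following holds:
\begin{enumerate}
\item[$(a)$] $X^n$ has an absolutely irreducible component defined over $\F_q$ of degree at most $10^5/\delta$;
\item[$(b)$] $d\geq (\delta/10^5)^{5/3}q^{2/3}$.
\end{enumerate}
\end{cor}

\noindent\textit{Note}. The proof places the rational points of $X$ on two Frobenius graphs in $\A^2\times\A^2$, which are exchanged by a square root of the Frobenius map. We show that they lie on a unique irreducible hypersurface of small degree. This hypersurface is then invariant, and a comparison of bidegrees forces $q$ to be a square. The use of an intermediate power of Frobenius goes back to Bombieri \cite{B}. Cochrane, Cochrane and Spencer \cite{CCS} have recently detected subfields, in a problem on sumsets of multiplicative subgroups, from the uniqueness of an auxiliary polynomial which vanishes identically. Our Proposition \ref{lower} is a variant of a theorem of Chardin and Philippon \cite{CP}, and the reduction to curves follows the effective Bertini arguments of \cite{K, CM}. The constants are not optimized, and we do not know whether Theorem \ref{main} is sharp for $d=q^{\alpha}$ with $1/4<\alpha<2/3$.

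\section{Notation and preliminary results}

Write $q=p^s$ with $p$ prime, and let $k$ be an algebraic closure of $\F_q$. Polynomials and algebraic sets are taken over $k$ unless otherwise stated. If $x$ is a point of an affine space and $t=p^j$ with $j\in\mathbb{Z}$, then $x^t$ is obtained by raising the coordinates of $x$ to the power $t$. Put
$$E:=\max\{q,\ d^{8/5}q^{3/5}\}.$$
Then $d^{4/3}q^{2/3}=q^{1/6}(d^{8/5}q^{3/5})^{5/6}\leq E$, and $d^2\leq E$ whenever $d\leq q$.

\begin{rem}\label{trivial}
An algebraic set of pure dimension $e$ and degree $d$, not necessarily defined over $\F_q$, has at most $dq^e$ rational points if it is affine, and at most $d(q^e+\dots+1)\leq 2dq^e$ if it is projective {\em \cite{LR}}.
\end{rem}

\begin{rem}\label{contact}
If two polynomials in two variables vanish to order at least $m$ on a plane curve $X$ at a nonsingular point $x$, then their intersection multiplicity at $x$ is at least $m$. Indeed, both vanish on the subscheme of $X$ of length $m$ supported at $x$.
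\end{rem}

Let $X$ be an absolutely irreducible plane curve of degree $d$ and geometric genus $g$ over $\F_q$. A \emph{general} point of $X$ is one outside a suitable finite set. Let $1\leq c<d$ and $M:=c(c+3)/2$. The intersection multiplicities of $X$ with the curves of degree $c$ at a general point $x$ are $M+1$ integers $0=\epsilon_0<\dots<\epsilon_M$ independent of $x$, called the \emph{orders}. Put $\epsilon(c):=\epsilon_M$. This multiplicity is attained by a unique curve of degree $c$, the \emph{osculating curve}, whose coefficients are rational functions of $x$.

\begin{thm}[{\cite[$\S\S 1,2$]{SV}}]\label{SV}
With the above notation, the following hold:
\begin{enumerate}
\item[(a)] if $\epsilon$ is an order and $\binom{\epsilon}{\mu}\not\equiv 0\pmod p$, then $\mu$ is an order;
\item[(b)] there is a sequence $\nu_0<\dots<\nu_{M-1}$, obtained by omitting one order, and an effective divisor of degree $(2g-2)\sum\nu_i+(q+M)cd$ on the nonsingular model of $X$, whose multiplicity at each rational point is at least $M$ and at least $\sum_{i=1}^M(\epsilon_i-\nu_{i-1})$;
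\item[(c)] the omitted order is $\epsilon_M$, unless $x^q$ lies on the osculating curve at $x$ for general $x$.
\end{enumerate}
\end{thm}

\begin{rem}\label{SVbounds}
Let $N$ be at most the number of nonsingular rational points of $X$. Since $2g-2\leq d^2$, $M\leq 2c^2$ and $M\leq\epsilon(c)$, {\em Theorem \ref{SV}} gives
\begin{equation}\label{sv1}
N\leq 2\epsilon(c)d^2+2qd/c.
\end{equation}
If $x^q$ is not on the osculating curve at a general point $x$, it also gives
\begin{equation}\label{sv2}
N\leq 3c^2d^2+qcd/\epsilon(c).
\end{equation}
\end{rem}

Next, consider $\A^4=\A^2\times\A^2$ with coordinates $(y,z)$. The \emph{bidegree} of a polynomial is the pair of its total degrees in $y$ and in $z$. An inequality between pairs means that inequality in each entry. For $V\subseteq\A^4$ and a real number $t>0$, let $h_V(t)$ be the dimension of the space of restrictions to $V$ of the polynomials of degree $<t$. Define $h_V(t_1,t_2)$ in the same way with bidegree $<(t_1,t_2)$. The number of monomials of degree $<t$ in $e$ variables lies between $t^e/e!$ and $(t+e)^e/e!$.

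\begin{thm}[\cite{Ch}]\label{upper}
If $V\subseteq\A^4$ is irreducible of dimension $e$, then $h_V(t)\leq\deg V\binom{\lceil t\rceil-1+e}{e}$. In particular $h_V(t)\leq\deg V\,(1.4\,t)^e/e!$ for $t\geq 10$.
\end{thm}

Let $u_1$ and $u_2$ be general linear forms in $y$ and in $z$, respectively. If they are algebraically independent on an irreducible surface $V\subset\A^4$, put
$$\beta(V):=[k(V):k(u_1,u_2)],$$
and extend $\beta$ additively to unions of such surfaces.

\begin{rem}\label{bezout}
If two coprime polynomials of bidegrees $(a_1,a_2)$ and $(b_1,b_2)$ vanish on $V$, then $\beta(V)\leq a_1b_2+a_2b_1$. This is B\'ezout's theorem on $\PP^1\times\PP^1$ over $k(u_1,u_2)$.
\end{rem}

\begin{prop}\label{lower}
Let $V\subseteq\A^4$ be a union of irreducible components of dimension $e\geq 1$ of the zero set of a family $\mathcal F$ of polynomials.
\begin{enumerate}
\item[(a)] If the members of $\mathcal F$ have degree $<t/10$, then
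$$h_V(t)\geq\deg V\,(0.7\,t)^e/e!.$$
\item[(b)] If $e=2$, $\beta(V)$ is defined and the members of $\mathcal F$ have bidegree $<(t_1/20,t_2/20)$, then
$$h_V(t_1,t_2)\geq 0.81\,\beta(V)\,t_1t_2.$$
\end{enumerate}
\end{prop}

\noindent\textit{Proof.} The case $e=4$ is clear, so let $m:=4-e\geq 1$. Take linear coordinates $u_1,\dots,u_e,v_1,\dots,v_m$. In (a) they are general, and in (b) the pairs $(u_1,v_1)$ and $(u_2,v_2)$ are general coordinates on the two factors. Put $K:=k(u_1,\dots,u_e)$. The product $\Pi$ of the function fields of the components of $V$ has dimension $\deg V$, respectively $\beta(V)$, over $K$.

The generic points of these components are isolated zeros of $\mathcal F$ in $\A^m_K$. They remain isolated zeros of $m$ general $k$-linear combinations $f_1,\dots,f_m$ of members of $\mathcal F$. Let $R$ be the product of the local rings of $K[v]/(f_1,\dots,f_m)$ at these points. It is a finite $K$-algebra which maps onto $\Pi$. Changing one variable at a time, write
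$$f_i(v)-f_i(v')=\sum_j g_{ij}(v,v')(v_j-v_j'),$$
where every monomial in $v$ occurring in $g_{ij}$ divides a monomial of $f_i$. Let $\omega\in R\otimes_KR$ be the class of $\det(g_{ij})$. Cramer's rule gives $(v_j-v'_j)\omega=0$, so the map
$$\mathrm{Hom}_K(R,K)\to R,\qquad \lambda\mapsto(1\otimes\lambda)(\omega),$$
is $R$-linear. It is bijective, as in \cite{SS}. Indeed, after extending scalars to $\overline K$, a nonzero kernel would contain a simple submodule, and hence the evaluation at some point $\xi$. But $\det(g_{ij}(v,\xi))$ is the determinant of a matrix expressing the regular sequence $f_1,\dots,f_m$ in terms of the $v_j-\xi_j$. By Wiebe's theorem \cite[$\S 2.3$]{BH} such a determinant generates the socle of the local ring at $\xi$, so it is not zero.

Therefore $\Pi$ has a $K$-basis of monomials in $v$ occurring in $\det(g_{ij})$. They have degree at most $0.3\,t$ in (a), and bidegree at most $(0.1\,t_1,0.1\,t_2)$ in (b). Multiply them by the monomials in $u$ of degree $<0.7\,t$, respectively of bidegree $<(0.9\,t_1,0.9\,t_2)$. The products are linearly independent over $k$ on $V$, and counting them gives both statements. \hfill{$\square$}

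\section{Proof of Theorem \ref{hermitian}}

Since $10^3E\leq N_q(X)\leq 2dq$, we have $1<d\leq q$ and so $d^2\leq E$. From now on $X$ denotes the affine part of the curve, and $N$ is the number of its nonsingular rational points. We have discarded at most $d^2$ points, which is at most one thousandth of the original number. Hence
\begin{equation}\label{N}
999E\leq N\leq dq,\qquad N^3\geq 10^8q^2d^4.
\end{equation}
Put
$$r:=p^{\lfloor s/2\rfloor},\qquad r':=q/r,\qquad \gamma:=r'/r\in\{1,p\},\qquad D:=\sqrt{qd^2/N}\geq 1.$$
Thus $q$ is a square if and only if $\gamma=1$.

\bigskip

\noindent\textit{Claim 1.} There is a positive integer $c\leq 5qd/N<d$ such that $P:=\epsilon(c)$ is a power of $p$ and $P/c\geq N^2/(20qd^3)$. Moreover, the osculating curve $C_x$ of degree $c$ at a general point $x$ is reduced and irreducible, and contains $x^q$.

\smallskip

\noindent Let $c_0:=\lceil 4qd/N\rceil\leq 5qd/N$. By \eqref{sv1} we have $\epsilon(c_0)\geq N/(4d^2)$. Let $c$ be the smallest integer in $[1,c_0]$ at which $\epsilon(c)/c$ is maximal. Then $P/c\geq N^2/(20qd^3)$. If $C_x$ were the sum of two curves of positive degrees $c_1,c_2$, we would get $P\leq\epsilon(c_1)+\epsilon(c_2)<(c_1+c_2)P/c=P$. If $x^q\notin C_x$, then \eqref{sv2} would give $N\leq 95q^2d^4/N^2$, against \eqref{N}.

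By \eqref{N} we also have $P/c>2c_0$, so $P>2c^2$. Write $P=mp^j$ with $p\nmid m$. By Theorem \ref{SV}(a), $P-p^j$ is an order, so some curve $C'\neq C_x$ of degree $c$ meets $X$ at $x$ with this multiplicity. Remark \ref{contact} and B\'ezout's theorem for $C'$ and $C_x$ give $P-p^j\leq c^2<P/2$. Hence $m=1$. \hfill{Q.E.D.}

\bigskip

\noindent Define
$$L:=\min\{P,r\}/c,\qquad L':=\min\{P,r'\}/c.$$
As $P$ is a power of $p$, there are two possibilities:
$$\text{(i)}\ \ P\leq r\ \text{ and }\ L'=L;\qquad\qquad \text{(ii)}\ \ P\geq r'\ \text{ and }\ L'=\gamma L.$$
In case (i) we have $L=P/c$. In case (ii) we have $r'\leq P\leq cd$ by B\'ezout's theorem, so $L=q/(r'c)\geq q/(c^2d)$. In both cases Claim 1 gives the first inequality in
\begin{equation}\label{L}
L\geq\frac{N^2}{25qd^3}\geq 10^6D,
\end{equation}
and the second follows from $N^{5/2}\geq 999^{5/2}d^4q^{3/2}$.

Consider in $\A^2\times\A^2$ the two distinct irreducible curves
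$$\Delta:=\{(x,x^r):x\in X\},\qquad \Gamma:=\{(x^q,x^r):x\in X\}.$$
They share at least $N$ points, given by the rational points of $X$. Note that $\Gamma=\{(w^{r'},w):w\in X_r\}$, where $X_t$ denotes the plane curve $\{x^t:x\in X\}$ of degree $d$. So $\deg\Delta\geq rd$ and $\deg\Gamma\geq r'd$. The map
$$\tau(y,z):=(z^{r'},y^r)$$
is a homeomorphism of $\A^4$ for the Zariski topology, and it exchanges $\Delta$ and $\Gamma$. The polynomials of degree at most $m$ span a space of dimension at most $md+1$ on $X$, and therefore
\begin{equation}\label{hDelta}
h_\Delta(t)\leq 1.1\,rdt\quad (t\geq 10),\qquad h_\Delta(t_1,t_2)\leq d(t_1+rt_2)+1.
\end{equation}

\bigskip

\noindent\textit{Claim 2.} There is an irreducible surface $Z\supset\Delta\cup\Gamma$ such that $Z':=\tau^{-1}(Z)$ is different from $Z$,
$$\beta(Z)\geq rd/L,\qquad \beta(Z')\geq r'd/L'\geq rd/L,$$
and every polynomial of bidegree $<(L,L')$ which vanishes on $\Delta$ vanishes on $Z\cup Z'$.

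\smallskip

\noindent Let $f(x;y)=0$ be the equation of $C_x$. It is an absolutely irreducible polynomial of degree $c$ in $y$ with coefficients in $k(X)$. For $t\in\{r,r'\}$ let $Z_t$ be the closure of
$$\{(w,x^t):\ x\in X\ \text{general},\ f(x;w)=0\}.$$
It is an irreducible surface. Identify $k(X_t)$ with the field $k(X)^t$ of $t$-th powers. We use the following observation twice. Let $G(x;y)$ be a polynomial in $y$ with coefficients in $k(X)^t$ such that $G(x;x)=0$ on $X$. At a general point $x_0$ these coefficients are constant modulo the $t$-th power of the maximal ideal. Hence $G(x_0;y)$ vanishes to order at least $t$ on $X$ at $x_0$.

First, suppose that $H(y,z)$ vanishes on $\{(x,x^t):x\in X\}$ and has degree less than $\min\{P,t\}/c$ in $y$. By the observation and Remark \ref{contact}, the intersection multiplicity of $H(y,x_0^t)$ and $f(x_0;y)$ at $x_0$ is at least $\min\{P,t\}$. By B\'ezout's theorem $f(x_0;y)$ divides $H(y,x_0^t)$. Thus $H$ vanishes on $Z_t$.

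Second, let $G\in k(X)^t[y]$ be the irreducible equation of the generic fibre of $Z_t\to X_t$. Over an algebraic closure it has the same zeros as $f$, so $G$ is proportional to $f^m$ for some $m\geq 1$. The observation gives $mP\geq t$. Therefore
$$\beta(Z_t)=\deg G\cdot\deg X_t=mcd\geq tcd/\min\{P,t\}.$$

Now put $Z:=Z_r$. It contains $\Delta$ and $\Gamma$, because $x,x^q\in C_x$. Let $\sigma(y,z):=(z^{1/r'},y^{1/r'})$. This map is induced by an automorphism of $k$ followed by the exchange of the factors, so it preserves $\beta$ and reverses bidegrees. One checks that it sends $\{(x,x^{r'}):x\in X\}$ to $\Gamma$ and $Z_{r'}$ to $\tau^{-1}(Z)=Z'$. This gives the bounds for $\beta$. It also shows that a polynomial vanishing on $\Gamma$, of degree $<L'$ in $z$, vanishes on $Z'$. So a polynomial as in the claim vanishes on $Z$, hence on $\Gamma$, hence on $Z'$. Finally $Z\neq Z'$, since $Z'\subset X\times\A^2$ and $C_x\neq X$. \hfill{Q.E.D.}

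\bigskip

\noindent The common points of $\Delta$ and $\Gamma$ force $h_\Delta$ to be small already in low degrees.

\bigskip

\noindent\textit{Claim 3.} $h_\Delta(t)\leq 4400D^2t^2$ for every $t\geq 10$.

\smallskip

\noindent Put $B:=N/(r'd)$, so that $rd=BD^2$. If $t>B/2000$ the claim follows from \eqref{hDelta}. Assume that $t\leq B/2000$.

A polynomial of degree $<B$ restricts on $\Delta$ and on $\Gamma$ to a polynomial of degree $<N/d$ on $X$ and on $X_r$, respectively. If it vanishes on one of the two curves, then it has $N$ zeros on the other, and so it vanishes on both.

For $0\leq i\leq 4$ let $W_i$ be the zero set of the polynomials of degree $<B/10^i$ vanishing on $\Delta$. Then $\Delta\cup\Gamma\subseteq W_0\subseteq\dots\subseteq W_4$. Let $e_i$ be the largest dimension of a component of $W_i$ which contains $\Delta$ or $\Gamma$. Since $1\leq e_0\leq\dots\leq e_4\leq 4$, there is an $i\leq 3$ with $e_i=e_{i+1}=:e$. Put $T:=B/10^i\geq 2t$.

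If $e=1$, let $V:=\Delta\cup\Gamma$. Otherwise let $V$ be a component of $W_i$ of dimension $e$ containing one of the two curves. In both cases $V$ lies in $W_i$ and is a union of components of $W_{i+1}$. A polynomial of degree $<T$ vanishes on $V$ if and only if it vanishes on $\Delta$. Proposition \ref{lower}(a) and \eqref{hDelta} then give
$$\deg V\,(0.7\,T)^e/e!\leq h_V(T)=h_\Delta(T)\leq 1.1\,rdT.$$
This excludes $e=1$, because $\deg(\Delta\cup\Gamma)\geq 2rd$. So $e\geq 2$, and Theorem \ref{upper} gives
$$h_\Delta(t)=h_V(t)\leq 1.1\,rdT\left(\frac{2t}{T}\right)^e\leq\frac{4.4\,rdt^2}{T}\leq 4400D^2t^2,$$
as claimed. \hfill{Q.E.D.}

\bigskip

\noindent\textit{Claim 4.} There is an irreducible polynomial $Q$ of total degree $b<L/20$ which vanishes on $\Delta$ and divides every polynomial of bidegree $<(L/20,L'/20)$ vanishing on $\Delta$. Moreover,
\begin{equation}\label{b}
b\leq 2.2\cdot 10^6\,D^2/L,\qquad b^2<rd/(2L).
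\end{equation}

\smallskip

\noindent Put $t:=L/20$. By \eqref{L} and Claim 3 we have $h_\Delta(t)<t^4/24$. So a nonzero polynomial of degree $<t$ vanishes on $\Delta$, and so does one of its irreducible factors $Q$.

Suppose that $G$ has bidegree $<(L/20,L'/20)$, vanishes on $\Delta$ and is not a multiple of $Q$. By Claim 2, $Z$ and $Z'$ are two components of the surface $Q=G=0$. Proposition \ref{lower}(b) and Claim 2 give
$$h_\Delta(L,L')=h_{Z\cup Z'}(L,L')\geq 0.81\cdot\frac{2rd}{L}\cdot LL'=1.62\,rdL'.$$
On the other hand, $L\leq L'$ and $r\geq L\geq 10^6$, so \eqref{hDelta} gives $h_\Delta(L,L')\leq 1.1\,rdL'$. This contradiction proves the first assertion.

Let $m:=\lceil t\rceil$. The polynomials of degree $<t$ vanishing on $\Delta$ are exactly the multiples of $Q$ of such degree, and so
$$h_\Delta(t)=\binom{m+3}{4}-\binom{m-b+3}{4}\geq\frac bm\binom{m+3}{4}\geq\frac{bt^3}{24}.$$
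Comparing with Claim 3 we get $b\leq 2.2\cdot 10^6D^2/L$. Comparing with \eqref{hDelta} we get $b\leq 1.1\cdot 10^4rd/L^2$. The product of these inequalities and \eqref{L} yield $b^2\leq 0.03\,rd/L$. \hfill{Q.E.D.}

\bigskip

\noindent Let $(a,a')$ be the bidegree of $Q$. Let $\tilde Q$ be obtained by taking the $r$-th roots of the coefficients of $Q$, and put
$$Q^*(y,z):=\tilde Q(z^\gamma,y).$$
Then $(Q^*)^r=Q\circ\tau$, and $Q^*$ has bidegree $(a',\gamma a)$.

\bigskip

\noindent\textit{Claim 5.} $Q$ divides $Q^*$.

\smallskip

\noindent By Claim 2, $Q$ vanishes on $Z\cup Z'$. Hence $Q^*$ vanishes on $\tau^{-1}(Z)=Z'$, which contains $\Delta$. In case (ii) the bidegree of $Q^*$ is $<(L/20,L'/20)$, and Claim 4 applies. In case (i), if $Q$ and $Q^*$ were coprime, Claim 2 and Remark \ref{bezout} would give
$$\gamma rd/L\leq\beta(Z')\leq\gamma a^2+a'^2\leq 2\gamma b^2,$$
against \eqref{b}. \hfill{Q.E.D.}

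\bigskip

\noindent The zero set of $Q^*$ is the inverse image under $\tau$ of the zero set of $Q$, so it is irreducible. By Claim 5 we get $Q^*=\lambda Q^m$ with $\lambda\in k^*$ and $m\geq 1$. Comparing bidegrees, we find
$$a'=ma,\qquad \gamma a=ma'.$$
Since $Q$ is not constant, $\gamma=m^2$. But $\gamma\in\{1,p\}$. Hence $\gamma=m=1$, so $q=r^2$ is a square and $a=a'$.

After multiplying $Q$ by a scalar $\mu$ with $\mu^{r-1}=\lambda^r$, we have $Q^*=Q$. Write $Q=\sum A_{ij}M_i(y)M_j(z)$, where the $M_i$ are the monomials of degree at most $a$. The equality $Q^*=Q$ says that $A_{ji}=A_{ij}^r$, and in particular $A_{ij}\in\F_q$. The polynomial $Q(x,x^r)$ vanishes on $X$. It is not zero, because $a<L\leq r$ makes the monomials $M_iM_j^r$ distinct. Its homogeneous form is the required equation. Finally, \eqref{b} and \eqref{L} give
$$a\leq b\leq 5.5\cdot 10^7\,q^2d^5/N^3.$$
Since $N$ is at least $0.999$ times the number of rational points of the projective curve, the stated bound for $a$ follows. \hfill{$\square$}

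\section{Proof of Theorem \ref{main}}

Let $q$ be a non-square. If $d>q$ the bound follows from Remark \ref{trivial}, so we assume $d\leq q$. We first treat affine hypersurfaces by averaging over plane sections. These need not be irreducible, but it is enough that a fixed proportion of the points lie on components of large degree.

\begin{prop}\label{affine}
Let $Y=\{F=0\}\subset\A^{n+1}$ be an absolutely irreducible hypersurface over $\F_q$ of degree at most $d$. Then $N_q(Y)\leq 12001\,q^{n-1}E$.
\end{prop}

\noindent\textit{Proof.} As $E$ is nondecreasing in $d$, we can suppose that $\deg F=d$. By Remark \ref{trivial}, $Y$ has at most $d^2q^{n-1}\leq q^{n-1}E$ singular rational points. Let $N$ be the number of the other rational points, and put
$$c:=\min\{d-1,\ \lfloor (q/6d)^{1/3}\rfloor\}.$$
Then $qd/(c+1)\leq\max\{q,\,2d^{4/3}q^{2/3}\}\leq 2E$. Call a triple $(x,v,w)$ of vectors of $\F_q^{n+1}$ \emph{good} if the origin is a nonsingular point of the plane curve $F(x+\xi v+\eta w)=0$ and lies on an absolutely irreducible component of degree $>c$.

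Fix a nonsingular rational point $x$ of $Y$ and a vector $w$ not tangent to $Y$ at $x$. At least half of all $w\in\F_q^{n+1}$ qualify. Regard $v$ for the moment as a vector of indeterminates. The polynomial $F(x+\xi v+\eta w)$ is not divisible by $\xi$, and after inverting $\xi$ a change of variables turns it into $F(v)$. It is therefore irreducible in $k[v,\xi,\eta]$, and so in $k(v)[\xi,\eta]$, where its degree is $d$.

Let $\phi$ be the power series with $\phi(0)=0$ and $F(x+u+\phi(u)w)=0$. The branch of our curve at the origin is $\eta=\phi(\xi v)$. Form the matrix whose rows list the coefficients of $1,\xi,\dots,\xi^{cd}$ in the series
$$\xi^i\phi(\xi v)^j,\qquad i+j\leq c.$$
Its entries are polynomials in $v$ of degree at most $cd$. Its rows are independent over $k(v)$, because a curve of degree at most $c<d$ cannot meet an irreducible curve of degree $d$ with multiplicity $>cd$. So some maximal minor is a nonzero polynomial in $v$ of degree at most $\binom{c+2}{2}cd\leq 3c^3d\leq q/2$. This minor is nonzero for at least half of all $v\in\F_q^{n+1}$. For these $v$ no curve of degree at most $c$ contains the branch, and $(x,v,w)$ is good. Hence there are at least $Nq^{2n+2}/4$ good triples.

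Now fix any triple $(o,v,w)$ and count the pairs $(\xi,\eta)\in\F_q^2$ for which $(o+\xi v+\eta w,v,w)$ is good. They are nonsingular rational points of $F(o+\xi v+\eta w)=0$ on components of degree $>c$. There are at most $d/(c+1)$ such components, and those through a nonsingular rational point are defined over $\F_q$. Since $q$ is not a square, Theorem \ref{hermitian} bounds the number of pairs by
$$10^3\left(\frac{qd}{c+1}+d^{8/5}q^{3/5}\right)\leq 3000E.$$
Each good triple arises $q^2$ times in this way. Thus $Nq^{2n+4}/4\leq 3000\,q^{3n+3}E$, that is, $N\leq 12000\,q^{n-1}E$. \hfill{$\square$}

\bigskip

Let now $X^n\subseteq\PP^m$ be as in Theorem \ref{main}. Remove a coordinate hyperplane which does not contain $X^n$. This discards at most $2dq^{n-1}$ rational points, and leaves an affine variety $X_0$ with $N_0\leq dq^n\leq q^{n+1}$ rational points.

A random linear map $\pi:\F_q^m\to\F_q^{n+1}$ identifies two given distinct points with probability $q^{-n-1}$. So some $\pi$ identifies at most $N_0/2$ pairs of rational points of $X_0$, and then their images number at least $N_0/2$. The closure $Y$ of $\pi(X_0)$ is absolutely irreducible, defined over $\F_q$ and of degree at most $d$. By Proposition \ref{affine} if $\dim Y=n$, and by Remark \ref{trivial} otherwise, we have $N_q(Y)\leq 12001\,q^{n-1}E$. Therefore
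$$N_q(X^n)\leq 24002\,q^{n-1}E+2dq^{n-1}\leq 3\cdot 10^4\,q^{n-1}E,$$
which is the required bound. The last assertion of the theorem comes from a classical example.

\begin{prop}\label{example}
Let $q=p^3$ and $d=p^2+p+1$. For fixed $n$ and $p\to\infty$, the nonsingular hypersurface $X_0^d+\dots+X_{n+1}^d=0$ has $(1+o(1))\,d^{8/5}q^{n-2/5}$ rational points.
\end{prop}

\noindent\textit{Proof.} The map $x\mapsto x^d$ is the norm from $\F_q^*$ onto $\F_p^*$, and its fibres have $d$ elements. The equation $1+a_1+\dots+a_{n+1}=0$ has at least $(p-1)^{n-1}(p-2)$ solutions in $(\F_p^*)^{n+1}$. So the number of rational points lies between $d^{n+1}(p-1)^{n-1}(p-2)$ and $d(q^n+\dots+1)$. Both numbers are asymptotic to $p^{3n+2}$, and so is $d^{8/5}q^{n-2/5}$. \hfill{$\square$}

\bigskip

It remains to deduce Corollary \ref{cor}. Suppose that $(a)$ and $(b)$ both fail. Then $d\leq q$ and $d^{8/5}q^{n-2/5}<10^{-5}\delta dq^n$, and fewer than $10^{-5}\delta d$ absolutely irreducible components are defined over $\F_q$. A rational point on any other component lies also on a distinct conjugate of it, so there are at most $2d^2q^{n-1}\leq 2d^{8/5}q^{n-2/5}$ such points. Applying Theorem \ref{main} to the components defined over $\F_q$, we get
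$$N_q(X^n)\leq 0.3\,\delta dq^n+(3\cdot 10^4+2)\,d^{8/5}q^{n-2/5}<\delta dq^n,$$
a contradiction.

\end{document}
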